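\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\partial}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\jn}{\langle n\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}_\Gamma}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sq}{\mathsf{p}}
\newcommand{\sz}{\mathsf{z}}
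\newcommand{\sw}{\mathsf{w}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\Ran}{\operatorname{Ran}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Generic Absence of Breathers of Any Size in\\ Nonlinear Schr\"odinger / Gross-Pitaevskii Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}

Radiation damping is expected to drive the trapped part of a solution of a nonlinear Schr\"odinger / Gross-Pitaevskii equation to a standing wave. Its existing theory concerns small oscillations, and rests on the non-vanishing of a coefficient in a perturbation series, the Fermi Golden Rule. We prove a {\it non-perturbative} form of this rule for time-periodic states. For the cubic equation on $\R^3$, focusing or defocusing, there is a residual set of Schwartz potentials for which
\begin{equation*}
\psi\in C(\R;H^1),\quad \psi(t+T)=e^{i\alpha}\psi(t)\qquad\Longrightarrow\qquad \psi(t,x)=e^{-i\omega t}Q(x).
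\end{equation*}
The nonlinearity is held fixed. Nothing is assumed about the size, period or spatial decay of $\psi$, or about the spectrum of $-\Delta+V$. The result persists under the tuning of finitely many parameters in the potential, and holds within every finite symmetry class, for instance for symmetric double wells.

\section{Introduction}

The subject of this article is the nonlinear Schr\"odinger / Gross-Pitaevskii (NLS/GP) equation
\begin{equation}\label{NLS}
i\D_t\psi=-\Delta\psi+V\psi+g|\psi|^2\psi,\qquad x\in\R^3,\quad g=\pm1,
\end{equation}
with a real, smooth, rapidly decaying potential $V$. Equations of this form model a Bose-Einstein condensate in a trap of finite depth, and light in a Kerr waveguide. In both cases the cubic term is dictated by the physics, and the potential is what one can adjust.

The simplest localized solutions are the {\it standing waves}
\begin{equation}\label{standing}
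\psi=e^{-i\omega t}Q(x),\qquad (-\Delta+V+g|Q|^2)Q=\omega Q,\qquad Q\in H^1 .
\end{equation}
When $g=0$ there are also superpositions of bound states, whose density oscillates forever. The nonlinearity is believed to destroy such oscillations, because it generates harmonics in the continuous spectrum and these carry mass to infinity.

For small oscillations this process is understood in detail \cite{SW,TY,GW1,Cu,CM1,CM2}. Gang and Weinstein \cite{GW2} even determine where the mass goes: when weakly excited neutral modes of a small ground state decay through their second harmonic, the ground state absorbs one half of their mass and the other half is radiated. All these results expand in the amplitude of the oscillation, and assume that a coefficient of the expansion is non-zero. This is the Fermi Golden Rule hypothesis.

At finite amplitude there is no expansion, and the first question is whether the damping can stop altogether. Call a solution $\psi\in C(\R;H^1)$ {\it periodic} if
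\begin{equation}\label{periodic}
\psi(t+T)=e^{i\alpha}\psi(t)\qquad\text{for some }T>0,\ \alpha\in\R\text{ and all }t,
\end{equation}
and call it a {\it breather} if it is periodic but not a standing wave. A breather is a counterexample to the resolution of solutions into standing waves and radiation. The integrable equation on the line, with $V=0$, has breathers \cite{SY}. Our main result is:
\begin{center}
{\it For a generic potential, equation \eqref{NLS} has no breathers of any size.}
\end{center}

There are two obstacles. A breather is smooth in time, so its high harmonics are extremely small, and no direct computation shows that they radiate. Also, a change of $V$ is linear and independent of time, so that by itself it creates no new frequencies. The main new step deals with both. We show that for generic $V$, and at every periodic solution $u$ simultaneously, variations of the potential can imitate an {\it arbitrary} variation $a(x,|u|^2)u$ of the nonlinearity, modulo the range of the linearized operator. Among such variations there are rapidly oscillating ones whose radiation is explicit and non-zero.

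Section \ref{sec:setup} collects the facts we need about periodic solutions and their linearization. The results are stated and discussed in Section \ref{sec:main}. Section \ref{sec:proof} derives them from the imitation property, which is proved in Section \ref{sec:local}. Section \ref{sec:ext} treats higher powers. Technical estimates are proved in Appendices \ref{app:helm} and \ref{app:reg}.

\subsection{Notation}
\begin{itemize}
\item[(1)] $\jx=(1+|x|^2)^{1/2}$ and $\T=\R/2\pi\Z$. The $L^p(\R^3)$ norm is $\|\cdot\|_p$.
\item[(2)] Functions on $\T\times\R^3$ are expanded as $u(\theta,x)=\sum_{n\in\Z}u_n(x)e^{-in\theta}$.
\item[(3)] $N(u)=|u|^2u$ and $N'(u)w=2|u|^2w+u^2\bar w$.
\item[(4)] $(f,h)=\int_{\T\times\R^3}f\bar h$, and $Y$ is the space with norm $\|f\|_Y=\|\jx^2f\|_{L^2(\T\times\R^3)}$.
\item[(5)] Since $N'(u)$ is only real linear, spans, ranges and dimensions are taken over $\R$.
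\item[(6)] A set is {\it residual} if its complement is a countable union of nowhere dense sets.
\end{itemize}

\section{Review of the set up}\label{sec:setup}

\subsection{Assumptions on the potential}

Fix a finite subgroup $\Gamma\subset O(3)$, which may be trivial. We assume:
\begin{enumerate}
\item[(V1)] $V$ is a real Schwartz function;
\item[(V2)] $V(\gamma x)=V(x)$ for all $\gamma\in\Gamma$.
\end{enumerate}
These potentials form a separable Fr\'echet space $\cS$, in which residual sets are dense. Solutions are not required to have any symmetry.

\subsection{Periodic solutions}

Given \eqref{periodic}, put $E=2\pi/T$ and choose $\omega$ with $e^{-i\omega T}=e^{i\alpha}$. Then $\psi=e^{-i\omega t}u(Et,x)$, where $u\in C(\T;H^1)$ solves
\begin{equation}\label{ueq}
L_\lambda u+Vu+gN(u)=0,\qquad L_\lambda:=-\Delta-\omega-iE\D_\theta,\qquad\lambda:=(\omega,E).
\end{equation}
On the $n$th harmonic $L_\lambda$ acts as $-\Delta-\tau_n$, with $\tau_n:=\omega+nE$. We are free to change $\omega$ by a multiple of $E$, so we always take $\lambda$ in one of the sets
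\begin{equation*}
\Lambda_1=\{E>0,\ \omega/E\notin\Z\},\qquad \Lambda_0=\{E>0,\ \omega=0\}.
\end{equation*}
In $\Lambda_0$ the harmonic $n=0$ lies at the threshold of the continuous spectrum. In $\Lambda_1$ no harmonic does. We also call $u$ a periodic solution, or a breather, and write $M(x):=\sup_\theta|u(\theta,x)|$.

The following facts about the Helmholtz equation are classical; see Appendix \ref{app:helm}.

\begin{lemma}\label{lem:helm}
Let $\tau\in\R$, $w\in L^2(\R^3)$ and $(-\Delta-\tau)w=f$.
\begin{itemize}
\item[(a)] If $f\in L^{4/3}$, then $|w|\le(4\pi|x|)^{-1}*|f|$, and $\|w\|_4\le C|\tau|^{-1/4}\|f\|_{4/3}$ for $\tau\ne0$.
\item[(b)] If $\tau\neq0$ and $s\in\{1,2,3\}$, then $\|\jx^{s-1}w\|_{H^2}\le C(|\tau|+|\tau|^{-1})^C\|\jx^sf\|_2$. If $|\tau|\ge1$, then $\|w\|_2\le C|\tau|^{-1/2}\|\jx f\|_2$.
\item[(c)] If $\tau\ge0$ and $\jx^2f\in L^2$, then $\hat f(\xi)=0$ whenever $|\xi|^2=\tau$. If $\tau=0$, then $\|w\|_2\le C\|\jx^2f\|_2$.
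\end{itemize}
\end{lemma}

The first statement in (c) is the condition of no radiation. It forces periodic solutions to be smooth and localized, as we show in Appendix \ref{app:reg}.

\begin{proposition}\label{prop:reg}
Let $u$ be a periodic solution.
\begin{itemize}
\item[(a)] $u$ is smooth and $M\in L^4\cap L^\infty$. For each $s\ge0$, the norm of $u$ in $L^4(\R^3;H^s(\T))$ is bounded in terms of $s$ and of upper bounds for $\|M\|_4$, $\|V\|_2$, $|\omega|$ and $E^{-1}$.
\item[(b)] $M\le C\jx^{-3/2}$ and $\D_\theta u\in Y$. If $\lambda\in\Lambda_1$, then also $u\in Y$.
\item[(c)] If $|u|$ is independent of $\theta$, then $\psi$ is a standing wave.
\end{itemize}
\end{proposition}

\subsection{Linearization about a periodic solution}

The linearized operator and its domain are
\begin{equation*}
\cL:=L_\lambda+\cK,\qquad \cK w:=Vw+gN'(u)w,\qquad \cD:=\{w\in L^2(\T\times\R^3):\ L_\lambda w\in Y\},
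\end{equation*}
with $\|w\|_{\cD}:=\|L_\lambda w\|_Y$. The operator $\cL$ is formally symmetric with respect to $\Re(\cdot,\cdot)$.

\begin{lemma}\label{lem:compact}
Suppose that $\lambda_j\to\lambda$ within $\Lambda_0$ or within $\Lambda_1$, that $w_j\in L^2(\T\times\R^3)$, and that $L_{\lambda_j}w_j$ is bounded in $Y$. Then $(w_j)$ is bounded in $L^2$ and precompact in $L^2_{\rm loc}$. Consequently $\cD$ is a Hilbert space, $\cK:\cD\to Y$ is compact, and $\cL:\cD\to Y$ has finite dimensional kernel and closed range.
\end{lemma}

\begin{proof}
The non-zero $\tau_n$ stay uniformly away from $0$. By Lemma \ref{lem:helm}(b),(c),
\[
\|(w_j)_n\|_2\le C\jn^{-1/2}\|\jx^2(L_{\lambda_j}w_j)_n\|_2 ,
\]
and each fixed harmonic is bounded in $H^2$. This proves the first assertion and the completeness of $\cD$. The coefficients of $\cK$ are $O(\jx^{-3})$ by Proposition \ref{prop:reg}(b), so $\cK$ is compact. Thus $\cL$ is a compact perturbation of an isometry.
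\end{proof}

\section{Main Theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
Fix $g=\pm1$, a finite group $\Gamma\subset O(3)$ and a finite dimensional subspace $\cW\subset\cS$. There is a residual set $\cG\subset\cS$ with the following property. If $V\in\cG+\cW$, then every solution $\psi\in C(\R;H^1)$ of \eqref{NLS} which satisfies \eqref{periodic} is a standing wave.
\end{theorem}

The theorem has a consequence for all bounded solutions: an oscillation of finite amplitude cannot remain nearly periodic for arbitrarily long. Let $\mathcal Q$ be the set of all profiles $Q$ in \eqref{standing}, including $0$.

\begin{theorem}\label{thm:dyn}
Let $V\in\cG+\cW$. For all $K\ge1$ and $\epsilon>0$ there is $\delta>0$ such that the following holds. Let $\psi$ solve \eqref{NLS} with $\|\psi(t)\|_{H^1}\le K$ for $|t|\le\delta^{-1}+K$. Suppose that for some $T\in[K^{-1},K]$ and $\alpha\in\R$,
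\[
\|\psi(t+T)-e^{i\alpha}\psi(t)\|_{L^2(|x|<1/\delta)}\le\delta\qquad\text{for }|t|\le\delta^{-1}.
\]
Then $\|\psi(0)-Q\|_{L^2(|x|<K)}\le\epsilon$ for some $Q\in\mathcal Q$.

In particular, if $\psi$ is bounded in $H^1$ for $t\ge0$ and $\psi(t+T)-e^{i\alpha}\psi(t)\to0$ in $L^2_{\rm loc}$ as $t\to\infty$, then $\psi(t)$ approaches $\mathcal Q$ in $L^2_{\rm loc}$.
\end{theorem}

\begin{proof}
Otherwise there are counterexamples $\psi_j$ with $\delta_j\to0$. They are bounded in $H^1$ and uniformly Lipschitz in $t$ with values in $H^{-1}$. Along a subsequence $T_j$ and $e^{i\alpha_j}$ converge, and $\psi_j$ converges in $C_{\rm loc}(\R;L^2_{\rm loc})$ to a solution $\psi\in L^\infty(\R;H^1)$ satisfying \eqref{periodic}. By uniqueness in $L^\infty_tH^1$ and local well-posedness \cite[Chapter 4]{Caz}, $\psi\in C(\R;H^1)$. Theorem \ref{thm:main} gives $\psi(0)\in\mathcal Q$, a contradiction. For the last statement apply the first to time translates of $\psi$.
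\end{proof}

\begin{remark}
{\bf Infinite codimension:} The subspace $\cW$ is arbitrary. So breathers cannot be produced from a generic potential by adjusting the coefficients of finitely many prescribed perturbations.

\smallskip\noindent
{\bf Symmetry and degeneracy:} A non-trivial $\Gamma$ allows the degenerate and nearly degenerate eigenvalues that motivate \cite{GW1,GW2}. If $\Gamma$ is generated by a reflection, the theorem says that a generic symmetric double well supports no exactly periodic oscillation of the density, at any mass.

\smallskip\noindent
{\bf What is not proved:} Theorem \ref{thm:main} is not the soliton resolution conjecture. It leaves open the existence of non-radiating solutions with more complicated time dependence, such as quasi-periodic ones, for which Lemma \ref{lem:compact} fails. It gives no damping rate, does not cover continuous symmetry groups, and does not exhibit an element of $\cG$.
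\end{remark}

\subsection{Relation to previous work}

The nonlinear Fermi Golden Rule goes back to Sigal \cite{Si}, who showed that periodic and quasi-periodic solutions of linear equations are destroyed by generic small nonlinear perturbations. This is the closest predecessor of Theorem \ref{thm:main}. The dynamical results \cite{SW,TY,GW1,GW2,Cu,CM1,CM2} exclude breathers near zero or near a ground state, under a Fermi Golden Rule hypothesis. In \cite{CM2} that hypothesis is reduced to a simpler one by varying the nonlinearity. The survey \cite{CM3} discusses the difficulty of verifying it. For Klein-Gordon equations, the non-persistence of the sine-Gordon breather \cite{BMW,De} and the non-existence of small breathers \cite{GGSZ} are perturbative results as well. Long-lived, nearly periodic solutions in one dimensional double wells are constructed in \cite{MW}, and their fate is discussed in \cite{CMa}.

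For large data, Tao \cite{Tao} obtained a compact attractor for radial solutions of defocusing equations with a potential in high dimensions. The dynamics on such attractors is the main open question. We know of no earlier result that excludes breathers of arbitrary size for a fixed power nonlinearity and generic trapping potentials.

The proof has three parts.
\begin{itemize}
\item[{\bf Part 1}:] For generic $V$, a solution of the linearized equation that is orthogonal to all variations of the potential is orthogonal to all variations of the nonlinearity (Proposition \ref{prop:local}). Here we regard the equation as an evolution in $x_1$, with $V$ as a control. One algebraic step is akin to the comparison of observation spaces in control theory \cite{WS}.
\item[{\bf Part 2}:] Hence variations of the potential make a breather radiate in infinitely many independent ways (Theorem \ref{thm:FGR}). This replaces the Fermi Golden Rule.
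\item[{\bf Part 3}:] A breather has only finitely many parameters with which to compensate (Proposition \ref{prop:thin}).
\end{itemize}
Parts 2 and 3 follow the pattern of Henry's extension \cite{He} of Smale's transversality theorem \cite{Sm} to operators with infinite dimensional cokernel, including the use of rapidly oscillating test functions. We give direct proofs.

\section{A non-perturbative Fermi Golden Rule and the proof of Theorem \ref{thm:main}}\label{sec:proof}

For a periodic solution $u$, a function $\zeta\in L^2_{\rm loc}(\T\times\R^3)$ and $q=0,1,2,\dots$, define
\begin{equation}\label{mq}
m_q(x):=\sum_{\gamma\in\Gamma}\int_\T\big(|u|^{2q}\Re(\bar u\zeta)\big)(\theta,\gamma x)\,d\theta .
\end{equation}
We say that $V$ has property {\bf (P)} if the following holds.
\begin{itemize}
\item[{\bf (P)}] For every periodic solution $u$ and every $\zeta\in L^2_{\rm loc}$ with $\cL\zeta=0$, the vanishing of $m_0$ almost everywhere implies the vanishing of every $m_q$ almost everywhere.
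\end{itemize}

\begin{proposition}\label{prop:local}
There is a residual set $\cG_0\subset\cS$ such that every $V\in\cG_0+\cW$ has property {\bf (P)}.
\end{proposition}

The proof is in Section \ref{sec:local}.

\subsection{Variations of the potential produce radiation}

\begin{theorem}\label{thm:FGR}
If $V$ has property {\bf (P)} and $u$ is a breather, then the functions $Zu$, with $Z\in\cS\cap C_c^\infty$, span an infinite dimensional subspace of $Y/\Ran\cL$.
\end{theorem}

\begin{proof}
Suppose not. Then
\[
\cR:=\Ran\cL+\{Zu:\ Z\in\cS\cap C_c^\infty\}=\Ran\cL\oplus F,\qquad\dim F<\infty,
\]
and $\cR$ is closed in $Y$.

\smallskip
{\it Step 1. $\cR$ contains variations of the nonlinearity.}
By Proposition \ref{prop:reg}(c) there is a point $x_0$ at which $|u(\cdot,x_0)|^2$ is not constant. By continuity we may assume that the points $\gamma x_0$, $\gamma\in\Gamma$, are distinct. By Sard's theorem, $|u(\cdot,x_0)|^2$ takes a value $\rho_0>0$ that is a regular value of every function $|u(\cdot,\gamma x_0)|^2$.

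The implicit function theorem gives a neighborhood $O=B\times I$ of $(x_0,\rho_0)$ with two properties. The balls $\gamma B$ are disjoint. For $(x,\rho)\in O$, the solutions $(\theta,\gamma)$ of $|u(\theta,\gamma x)|^2=\rho$ form $J\ge1$ pairwise distinct smooth branches $(\theta_j(x,\rho),\gamma_j)$, on which $\D_\theta|u|^2\ne0$. For $a\in C_c(O)$ put
\[
s_a(\theta,\gamma x):=a\big(x,|u(\theta,\gamma x)|^2\big)\,u(\theta,\gamma x),\qquad x\in B,\ \gamma\in\Gamma,
\]
and $s_a=0$ elsewhere. We claim that $s_a\in\cR$ when $a$ is real.

A continuous functional on $Y$ that vanishes on $\cR$ has the form $\Re(\cdot,\zeta)$, with $\jx^{-2}\zeta\in L^2$. Since it vanishes on $\Ran\cL$, we have $\cL\zeta=0$. Since it vanishes on every $Zu$, we have $m_0=0$. By {\bf (P)} all $m_q$ vanish. For almost every $x$, the Weierstrass theorem then allows us to replace $|u|^{2q}$ in \eqref{mq} by $a(x,|u|^2)$. Integrating over $B$ gives $\Re(s_a,\zeta)=0$. The claim follows because $\cR$ is closed.

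\smallskip
{\it Step 2. Elements of $\cR$ emit little radiation at high frequency.}
For large $n$ and $\nu\in\mathbb S^2$ let
\[
e_{n,\nu}:=e^{-in\theta+ik_n\nu\cdot x},\qquad k_n:=\sqrt{\tau_n}.
\]
We claim that
\begin{equation}\label{norad}
\sup\big\{|(s,e_{n,\nu})|:\ s\in\cR,\ \|s\|_Y\le1,\ \nu\in\mathbb S^2\big\}\longrightarrow0\qquad\text{as }n\to\infty .
\end{equation}
By the open mapping theorem, $s=\cL w+y$ with $w$ bounded in $\cD$ and $y$ bounded in $F$. By Lemma \ref{lem:helm}(c), $(L_\lambda w,e_{n,\nu})=0$. Hence $(s,e_{n,\nu})=(\cK w+y,e_{n,\nu})$, and $\cK w+y$ lies in a fixed compact subset of $Y$. Finally $|(f,e_{n,\nu})|\le C\|\jx^2f_n\|_2$, which tends to zero uniformly on compact subsets of $Y$. This proves \eqref{norad}.

\smallskip
{\it Step 3. The functions $s_a$ violate \eqref{norad}.}
Changing variables from $\theta$ to $\rho$ on each branch gives
\[
(s_a,e_{n,\nu})=\int_Oa\,b_{n,\nu}\,dx\,d\rho,\qquad b_{n,\nu}:=\sum_{j=1}^Jc_j\,e^{in\theta_j-ik_n\nu\cdot\gamma_jx}.
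\]
Here $c_j$ is the value of $u/\big|\D_\theta|u|^2\big|$ at $(\theta_j,\gamma_jx)$. It is continuous and non-zero. Fix $0\le\beta\in C_c(O)$, $\beta\not\equiv0$, and take $a=\beta\,\overline{b_{n,\nu}}$. This function is bounded uniformly in $n$ and $\nu$. Applying Step 1 and \eqref{norad} to its real and imaginary parts, we get
\begin{equation}\label{bzero}
\sup_\nu\int_O\beta\,|b_{n,\nu}|^2\,dx\,d\rho\longrightarrow0 .
\end{equation}
Now expand the square, average over $\nu$, and take Ces\`aro means in $n$. A cross term with $\gamma_j\ne\gamma_l$ acquires the factor $\sin(k_nd)/(k_nd)$, where $d=|\gamma_jx-\gamma_lx|>0$, and tends to zero. A cross term with $\gamma_j=\gamma_l$ and $j\ne l$ contains $e^{in(\theta_j-\theta_l)}$ with $\theta_j\ne\theta_l$ in $\T$, so its Ces\`aro mean tends to zero. By dominated convergence the limit is $\sum_j\int_O\beta|c_j|^2>0$. This contradicts \eqref{bzero}.
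\end{proof}

\subsection{The potentials that admit a breather form a thin set}

For $\iota=0,1$, let $X_\iota$ be the set of triples $(V,\lambda,u)$ such that $V\in\cS$, $\lambda\in\Lambda_\iota$ and $u$ is a periodic solution. On the third component we use the norm
\[
\|\jx u\|_{L^\infty}+\|\D_\theta u\|_Y+\iota\|u\|_Y,
\]
where the last term is omitted if $\iota=0$. By Proposition \ref{prop:reg} this norm is finite, and $\jx u$ is continuous and vanishes at infinity. Hence $X_\iota$ is a separable metrizable space. Fix a norm $|\cdot|$ on $\cW$.

\begin{proposition}\label{prop:thin}
Let $(V_0,\lambda_0,u_0)\in X_\iota$, where $V_0$ has property {\bf (P)} and $u_0$ is a breather. This point has a neighborhood $\cU$ in $X_\iota$ such that, for every $K$, the set
\[
\mathcal Z_K:=\{V-W:\ (V,\lambda,u)\in\cU,\ W\in\cW,\ |W|\le K\}
\]
is nowhere dense in $\cS$.
\end{proposition}

\begin{proof}
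Let $\cL$, $\cK$ and $\cD$ refer to the given point. Let $\mu=(\mu_1,\mu_2)$ range over $\R^2$ if $\iota=1$, and over $\{0\}\times\R$ if $\iota=0$. Write $\mu\cdot u:=(\mu_1+i\mu_2\D_\theta)u$. This belongs to $Y$ and depends continuously on the point of $X_\iota$.

By Lemma \ref{lem:compact}, the operator $\mathcal A(w,\mu):=\cL w-\mu\cdot u_0$ has a kernel of finite dimension $d$. Choose a linear map $\ell(w,\mu)\in\R^d$ that is injective on this kernel, and that depends on $w$ only through its pairings with finitely many smooth, compactly supported functions. Set $m:=d+\dim\cW+1$. By Theorem \ref{thm:FGR} there are $Z_1,\dots,Z_m\in\cS\cap C_c^\infty$ such that the $Z_iu_0$ are linearly independent modulo $\Ran\mathcal A$. For $t\in\R^m$ write $t\cdot Z=\sum t_iZ_i$.

\smallskip
{\it Claim.} There are $\cU$ and $C$ such that, whenever $(V,\lambda,u),(V',\lambda',u')\in\cU$ and $V'-V=t\cdot Z+R$,
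\begin{equation}\label{lip}
|t|\le C\big(|\ell(u'-u,\lambda'-\lambda)|+\|\jx^2R\|_2\big).
\end{equation}

If not, there is a sequence of pairs, both members of which converge to $(V_0,\lambda_0,u_0)$, for which the bracket in \eqref{lip} is $o(|t_j|)$ and $t_j\ne0$. Subtracting the two equations \eqref{ueq}, we find that $w_j=u_j'-u_j$ and $\mu_j=\lambda_j'-\lambda_j$ satisfy
\begin{equation}\label{diff}
L_{\lambda_j}w_j=-\cK_jw_j+\mu_j\cdot u_j'-(t_j\cdot Z+R_j)u_j',\qquad \cK_j:=V_j+g\int_0^1N'(u_j+sw_j)\,ds .
\end{equation}
The right side belongs to $Y$, and the coefficients of $\jx^2(\cK_j-\cK)$ tend to zero uniformly.

Divide $w_j,\mu_j,t_j,R_j$ by $\|L_{\lambda_j}w_j\|_Y+|\mu_j|+|t_j|$, keeping the same names. By Lemma \ref{lem:compact}, along a subsequence $w_j\to w$ weakly in $L^2$ and strongly in $L^2_{\rm loc}$, while $\mu_j\to\mu$ and $t_j\to t$. Also $\|\jx^2R_j\|_2\to0$. The right side of \eqref{diff} therefore converges strongly in $Y$. In the limit $w\in\cD$ and
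\[
\mathcal A(w,\mu)+(t\cdot Z)u_0=0,\qquad\ell(w,\mu)=0,\qquad\|w\|_{\cD}+|\mu|+|t|=1 .
\]
The first equation forces $t=0$, and then the second forces $(w,\mu)=0$. This contradicts the third, and proves the claim.

\smallskip
Shrink $\cU$ so that $\ell(u,\lambda)$ is bounded on it. For each $U$ in the closure of $\mathcal Z_K$ choose $(V_j,\lambda_j,u_j)\in\cU$ and $|W_j|\le K$ such that $V_j-W_j\to U$ and $(\ell(u_j,\lambda_j),W_j)$ converges. Call the limit $P(U)\in\R^d\times\cW$. If $U$ and $U'$ lie in this closure and $U'-U=t\cdot Z$, then \eqref{lip}, applied with $R=W_j'-W_j+o(1)$, gives
\[
|t|\le C\,|P(U')-P(U)| .
\]
So the closure of $\mathcal Z_K$ meets each $m$-dimensional plane $\{U+t\cdot Z\}$ in a Lipschitz image of a subset of $\R^{m-1}$. Such a set has measure zero in the plane. Hence the closure has empty interior.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:main}.}
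Consider the points of $X_0$ and $X_1$ at which $V$ has property {\bf (P)} and $u$ is a breather. By the Lindel\"of property they are covered by countably many of the neighborhoods $\cU$ of Proposition \ref{prop:thin}. Let $\cG$ be obtained from $\cG_0$ by removing the corresponding sets $\mathcal Z_K$, $K=1,2,\dots$. Then $\cG$ is residual. If $U\in\cG$ and $W\in\cW$, then $U+W$ has property {\bf (P)}. If $U+W$ admitted a breather, $U$ would lie in one of the removed sets. \hfill$\square$

\section{Proof of Proposition \ref{prop:local}}\label{sec:local}

A solution of $\cL\zeta=0$ satisfies
\begin{equation}\label{zeta}
\Delta\zeta=\big(V-\omega-iE\D_\theta+gN'(u)\big)\zeta .
\end{equation}
By interior elliptic regularity, $\zeta$ is a smooth function of $x$ with values in the distributions on $\T$. Each step of the bootstrap costs one derivative in $\theta$. Since $u$ is smooth, the functions $m_q$ are smooth.

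Let $x_0$ range over a countable dense set of points with trivial stabilizer in $\Gamma$. Let $q\ge1$, and let $K$ be an integer so large that the images under $\Gamma$ of the ball $B=B(x_0,1/K)$ are disjoint. Define $\mathcal B(x_0,q,K)$ to be the set of $V\in\cS$ for which there exist:
\begin{itemize}
\item[(1)] $W\in\cW$ with $|W|\le K$;
\item[(2)] a periodic solution $(\lambda,u)$ for the potential $V+W$, with $|\omega|$, $E$, $E^{-1}$, $\|M\|_4$ and $\|M\|_\infty$ all at most $K$;
\item[(3)] a solution $\zeta$ of the linearized equation on $\T\times\Gamma B$, of $L^2$ norm at most $1$, such that $m_0\equiv0$ on $B$ and $|m_q(x_0)|\ge1/K$.
\end{itemize}
If {\bf (P)} fails for some $V+W$, then $V$ lies in one of these countably many sets. So it suffices to show that each of them is nowhere dense.

Suppose that $\mathcal B(x_0,q,K)$ is dense in an open set containing $V_0$. There is an integer $k_0$ such that this open set contains $V_0+Z$ whenever $Z\in\cS$ is supported in $\Gamma B$ and is small enough in $C^{k_0}$. On $B$ we use coordinates $(x_1,x')\in\R\times\R^2$ centered at $x_0$.

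\subsection{Potentials that realize all high order jets}

Enumerate the set $\mathfrak A$ of finitely supported rational sequences $a=(a_k)_{k\ge0}$ with $a_k=0$ for $k\le k_0$. For $h=1,2,\dots$, attach distinct points $y_h(a)\in(-1/h,1/h)$ to the first $h$ elements of $\mathfrak A$, and set
\[
z_h(x_1):=\sum_a\chi\Big(\frac{x_1-y_h(a)}{r_h}\Big)\sum_k\frac{a_k}{k!}\,(x_1-y_h(a))^k .
\]
Here $\chi$ is a smooth cutoff equal to $1$ near $0$. We take $r_h\le1/h$ so small that the supports are disjoint and $\|z_h\|_{C^{k_0}}\le1/h$. This is possible because each polynomial vanishes to order $k_0+1$.

Multiply $z_h$ by a fixed cutoff in $x'$, equal to $1$ near $x'=0$, so that for large $h$ the product is supported in $B$. Extend it by symmetry to $Z_h\in\cS$. For large $h$ we can choose $V_h\in\mathcal B(x_0,q,K)$ with $V_h-V_0-Z_h\to0$ in $\cS$. Let $W_h,\lambda_h,u_h,\zeta_h$ be the associated objects in (1)--(3). Passing to a subsequence, $W_h\to W$ and $\lambda_h\to\lambda=(\omega,E)$.

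Put $U_h=V_h+W_h$ and $U_0=V_0+W$. Then $U_h$ is bounded in $L^2$, each $\D_{x'}^\alpha U_h$ is bounded in $L^\infty(B)$, and
\begin{equation}\label{jets}
\D_1^k\D_{x'}^\alpha U_h\big(y_h(a),0\big)\longrightarrow v_{k,\alpha}(a):=\D_1^k\D_{x'}^\alpha U_0(x_0)+a_k\,\delta_{\alpha,0}\qquad\text{for every }a\in\mathfrak A .
\end{equation}
Thus one sequence of potentials realizes every $a$, at points that all converge to $x_0$.

\subsection{Convergence of the Cauchy data}

For each $\gamma\in\Gamma$, the functions $u_h(\theta,\gamma x)$ and $\zeta_h(\theta,\gamma x)$ solve \eqref{ueq} and \eqref{zeta} on $\T\times B$, with potential $U_h(x)$. We regard $\gamma$ as an extra variable and suppress it. Let $\D^\beta$ denote derivatives in the {\it tangential} variables $(\theta,x')$.

We claim that for each ball $B'\Subset B$ and each $\beta$ there is $N_\beta$ such that
\begin{equation}\label{tang}
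\D^\beta u_h\ \text{ is bounded in }L^\infty(\T;H^2(B')),\qquad \D^\beta\zeta_h\ \text{ is bounded in }H^{-N_\beta}(\T;H^2(B')).
\end{equation}
By Proposition \ref{prop:reg}(a) and \eqref{moser} below, all $\theta$-derivatives of $u_h$ and $N(u_h)$ are bounded in $L^\infty(\T;L^2(B))$. The interior elliptic estimate applied to \eqref{ueq} gives the first bound when $\D^\beta$ contains no $x'$-derivative.

We continue by induction on the number of $x'$-derivatives. In the differentiated equation $U_h$ carries only tangential derivatives, which are bounded. Each product contains at most one factor of top order, and that factor is bounded in $H^1$ by the previous step. The other factors are bounded in $H^2\subset L^\infty$. So $\Delta\D^\beta u_h$ is bounded in $L^2$, and the elliptic estimate applies again.

The same induction applies to \eqref{zeta}. There the tangential derivatives of the coefficients are bounded in $C^j(\T;L^\infty(B'))$ for every $j$, so multiplication by them is bounded on $H^{-N}(\T;L^2(B'))$. This proves \eqref{tang}.

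Since \eqref{tang} holds for all $\beta$, Sobolev embedding shows that near $x_0$ the functions
\[
\D^\beta u_h,\quad\D^\beta\D_1u_h\qquad\text{and}\qquad\D^\beta\zeta_h,\quad\D^\beta\D_1\zeta_h
\]
are bounded and uniformly H\"older continuous in $x$. The first two take values in $C^j(\T)$ for every $j$. The last two take values in a Sobolev space on $\T$ of negative order depending on $\beta$. Along a subsequence, all of them converge at $x_0$, in $C^\infty(\T)$ and in the sense of distributions respectively. They have the same limits at the points $(y_h(a),0)$. We call these limits the {\it limiting Cauchy data}. They do not depend on $a$.

\subsection{Algebraic consequences of the identity $m_0\equiv0$}

Introduce indeterminates $\su_\beta,\sq_\beta,\sz_\beta,\sw_\beta$ and their conjugates, standing for $\D^\beta u$, $\D^\beta\D_1u$, $\D^\beta\zeta$, $\D^\beta\D_1\zeta$. Introduce real indeterminates $\sv_{k,\alpha}$, standing for $\D_1^k\D_{x'}^\alpha U$. A tangential index equal to zero is omitted.

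On polynomials in these indeterminates, let $\sT_\theta,\sT_2,\sT_3$ be the derivations that raise the corresponding tangential index, with $\sT_\theta\sv_{k,\alpha}=0$. Let $\sD$ be the derivation that commutes with them and with conjugation, and satisfies
\begin{align*}
\sD\su&=\sq, & \sD\sq&=(\sv_0-\omega-iE\sT_\theta-\sT_2^2-\sT_3^2)\su+gN(\su),\\
\sD\sz&=\sw, & \sD\sw&=(\sv_0-\omega-iE\sT_\theta-\sT_2^2-\sT_3^2)\sz+gN'(\su)\sz, & \sD\sv_k&=\sv_{k+1}.
\end{align*}
On solutions of \eqref{ueq} and \eqref{zeta}, $\sD$ is just $\D_1$.

Let $\mathcal P$ be the space of polynomials that are homogeneous of degree one in the $\sz_\beta$, $\sw_\beta$ and their conjugates. For $P\in\mathcal P$ and $a\in\mathfrak A$, define the number $[P]_a$ as follows. Substitute the limiting Cauchy data and the values $v_{k,\alpha}(a)$, integrate over $\T$, and sum over $\Gamma$. The integral is the pairing of distributions with smooth functions. Put
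\[
\cI:=\{P\in\mathcal P:\ [\sD^lP]_a=0\ \text{ for all }l\ge0\text{ and }a\in\mathfrak A\},\qquad\varrho:=\Re(\bar\su\sz).
\]
Clearly $\sD\cI\subset\cI$. For each $h$, all the derivatives $\D_1^lm_0$ vanish at $(y_h(a),0)$. Letting $h\to\infty$ and using \eqref{jets}, we obtain
\begin{equation}\label{rhoI}
\varrho\in\cI .
\end{equation}

Let $\sB$ be the derivation that sends $\sq_\beta\mapsto\su_\beta$ and $\sw_\beta\mapsto\sz_\beta$, acts likewise on their conjugates, and annihilates all other indeterminates. It generates the jump of the Cauchy data across a potential concentrated on the plane $x_1=0$. Although we have varied only high order jets of the potential, $\cI$ is invariant under $\sB$.

\begin{lemma}\label{lem:B}
$\sB\cI\subset\cI$.
\end{lemma}

\begin{proof}
For $k\ge0$ let $\delta_k:=\D/\D\sv_{k,0}$. Checking on the indeterminates, we see that
\[
[\delta_k,\sD]=\delta_{k-1}\quad(k\ge1),\qquad[\delta_0,\sD]=\sB .
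\]
Define $\delta_{k-1}:=[\delta_k,\sD]$ recursively for $k\le0$, so that $\delta_{-1}=\sB$. Induction on $l$ gives, for every $c\in\Z$,
\begin{equation}\label{comm}
\delta_{l+c}\sD^lP=\sum_{i=0}^l\binom li\,\sD^i\delta_{i+c}P .
\end{equation}
Let $P\in\cI$. The function $a\mapsto[\sD^lP]_a$ is a polynomial in finitely many of the $a_k$, $k>k_0$, and it vanishes at all rational points. Its derivative in $a_{l+c}$ therefore vanishes. That is, $[\delta_{l+c}\sD^lP]_a=0$ whenever $l+c>k_0$.

Since $P$ involves only finitely many of the $\sv_k$, we have $\delta_{i+c}P=0$ for all large $i$. So \eqref{comm} shows that the polynomial
\[
l\ \longmapsto\ \sum_i\binom li\,[\sD^i\delta_{i+c}P]_a
\]
vanishes at all large integers. The polynomials $\binom li$ are linearly independent. Hence $[\sD^i\delta_{i+c}P]_a=0$ for all $i\ge0$ and $c\in\Z$. Taking $c=-1-i$ gives $[\sD^i\sB P]_a=0$ for all $i$.
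\end{proof}

\begin{lemma}\label{lem:top}
$\sB^{2q+2}\sD^{4q+2}\varrho=C_q\,|\su|^{2q}\Re(\bar\su\sz)$ with a constant $C_q\ne0$.
\end{lemma}

\begin{proof}
Give weight $1$ to $\su_\beta,\sz_\beta$, weight $2$ to $\sq_\beta,\sw_\beta$, the same weights to their conjugates, and weight $0$ to $\sv_{k,\alpha}$. Then $\sD$ raises the weight by at most one. The part that raises it by exactly one is the derivation $\sD_0$ given by
\[
\sD_0\su=\sq,\qquad\sD_0\sq=gN(\su),\qquad\sD_0\sz=\sw,\qquad\sD_0\sw=gN'(\su)\sz,\qquad\sD_0\sv_k=0 .
\]
So every monomial of $\sD^{4q+2}\varrho$ has weight at most $4q+4$, and hence has degree at most $2q+2$ in the indeterminates of weight two. The monomials of degree exactly $2q+2$ are those of $\sD_0^{4q+2}\varrho$ that contain no $\su$, $\sz$ or their conjugates. Call their sum $P_q(\sq,\sw)$. The operator $\sB^{2q+2}$ annihilates all the other monomials, and maps $P_q(\sq,\sw)$ to $(2q+2)!\,P_q(\su,\sz)$.

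To compute $P_q$, let $\phi(s)$ solve $\phi''=g|\phi|^2\phi$ with $\phi(0)=0$ and $\phi'(0)=\sq$. The variation of $\phi$ with respect to $\sq$, in the direction $\sw$, solves the linearized equation. Hence $P_q$ is the variation of $\frac12\D_s^{4q+2}|\phi|^2\big|_{s=0}$ in this direction. The recursion for the Taylor coefficients of $\phi$ gives
\[
\phi=\sq\sum_{j\ge0}\kappa_j\,g^j|\sq|^{2j}s^{4j+1},\qquad|\phi|^2=\sum_{j\ge0}\kappa_j'\,g^j|\sq|^{2j+2}s^{4j+2},\qquad\kappa_j,\kappa_j'>0 .
\]
Therefore $P_q=(4q+2)!\,(q+1)\,\kappa_q'\,g^q\,|\sq|^{2q}\Re(\bar\sq\sw)$.
\end{proof}

By \eqref{rhoI} and the two lemmas, $[\,|\su|^{2q}\Re(\bar\su\sz)]_a=0$. But this number is the limit, as $h\to\infty$, of the values $m_q(x_0)$, each of which has modulus at least $1/K$. This contradiction proves Proposition \ref{prop:local}. \hfill$\square$

\section{Extension to higher powers}\label{sec:ext}

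\begin{theorem}
Let $\sigma\ge2$ be an integer. Theorem \ref{thm:main} holds for the nonlinearity $N(\psi)=|\psi|^{2\sigma}\psi$ and periodic solutions in $C(\R;H^2)$.
\end{theorem}

\begin{proof}
Only the following points change.

In Appendix \ref{app:reg}, $M\in L^\infty$ by Sobolev embedding, and the source term is bounded in $H^1$, so Step 1 applies. The remaining steps are unchanged, because the additional factors of $u$ are bounded. The bound in Proposition \ref{prop:reg}(a) now also depends on $\|M\|_\infty$, which is controlled in Section \ref{sec:local}.

In \eqref{mq} replace $|u|^{2q}$ by $|u|^{2\sigma q}$. Polynomials in $\rho^\sigma$ are uniformly dense in the continuous functions on compact subsets of $[0,\infty)$, so the proof of Theorem \ref{thm:FGR} is unaffected.

In Lemma \ref{lem:top} use the weights $1/\sigma$ and $1+1/\sigma$ in place of $1$ and $2$. Now $|\phi|^2=\sum_j\kappa_j'g^j|\sq|^{2\sigma j+2}s^{(2\sigma+2)j+2}$ with $\kappa_j'>0$. The same argument shows that $\sB^{2\sigma q+2}\sD^{(2\sigma+2)q+2}\varrho$ is a non-zero multiple of $|\su|^{2\sigma q}\Re(\bar\su\sz)$.
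\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:helm}}\label{app:helm}

(a) Since $-\Delta$ has no eigenvalues,
\[
(-\Delta-\tau-i\kappa)^{-1}f=w+i\kappa(-\Delta-\tau-i\kappa)^{-1}w\longrightarrow w\quad\text{in }L^2\text{ as }\kappa\downarrow0 .
\]
The kernel of the resolvent is bounded in modulus by $(4\pi|x-y|)^{-1}$. The uniform Sobolev inequality of Kenig, Ruiz and Sogge \cite{KRS} states that $\|(-\Delta-z)^{-1}\|_{L^{4/3}\to L^4}\le C|z|^{-1/4}$ on $\R^3$, for $z\notin[0,\infty)$. Both estimates pass to the limit.

(b) The case $\tau<0$ is elementary. Let $\tau=1$. Since $\hat w=\hat f/(|\xi|^2-1)\in L^2$, the trace of $\hat f\in H^s$ on the unit sphere vanishes. Agmon's division theorem \cite[Theorem 3.2]{Ag} states that, for such $\hat f$ and $s>1/2$, the functions $\xi^\alpha\hat f/(|\xi|^2-1)$ with $|\alpha|\le2$ have $H^{s-1}$ norm at most $C\|\hat f\|_{H^s}$. Scaling gives both estimates for all $\tau>0$.

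(c) The function $\hat f\in H^2$ is continuous, and $(|\xi|^2-\tau)^{-2}$ is not integrable near any point where $|\xi|^2=\tau$. So $\hat f$ vanishes at such points. For $\tau=0$, Hardy's inequality on rays, using $\hat f(0)=0$, and then Hardy's inequality on $\R^3$ give
\[
\big\||\xi|^{-2}\hat f\big\|_2\le2\big\||\xi|^{-1}\nabla\hat f\big\|_2\le C\|\nabla^2\hat f\|_2 .
\]
\hfill$\square$

\section{Proof of Proposition \ref{prop:reg}}\label{app:reg}

Put $f=Vu+gN(u)$, so that $(-\Delta-\tau_n)u_n=-f_n$. A sequence indexed by $n$ is called {\it rapid} in a norm if that norm is $O(\jn^{-j})$ for every $j$.

\smallskip
{\it Step 1. $M\in L^4$.}
Let $I$ be a bounded time interval, and let $\varphi$ have frequency at most $k$, where $k\ge1$. Sobolev embedding in $t$ and the Strichartz estimate for $L^4_{t,x}$ give
\[
\|e^{it\Delta}\varphi\|_{L^4_xL^\infty_t(I)}\le Ck^{1/2}k^{1/4}\|\varphi\|_2 .
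\]
Summing over dyadic pieces, $\|e^{it\Delta}\varphi\|_{L^4_xL^\infty_t(I)}\le C\|\varphi\|_{H^1}$. An $H^1$ solution of \eqref{NLS} belongs to $L^{8/3}(I;W^{1,4})\subset L^{8/3}(I;L^\infty)$; see \cite[Chapter 4]{Caz}. Hence $V\psi+gN(\psi)\in L^1(I;H^1)$, and Duhamel's formula gives $M\in L^4$.

\smallskip
{\it Step 2. Regularity in time.}
For each $x$, the tame product estimate on $\T$ gives
\begin{equation}\label{moser}
\|N(u)(\cdot,x)\|_{H^s(\T)}\le C_sM(x)^2\|u(\cdot,x)\|_{H^s(\T)} .
\end{equation}
So $\|f\|_{L^{4/3}_xH^s_\theta}\le C(\|V\|_2+\|M\|_4^2)\|u\|_{L^4_xH^s_\theta}$. For $|n|\ge1+2|\omega|/E$ we have $|\tau_n|\ge|n|E/2$ and use Lemma \ref{lem:helm}(a). For the remaining $n$ we use $\|u_n\|_4\le\|M\|_4$. By Minkowski's inequality,
\[
\|u\|^2_{L^4_xH_\theta^{s+1/4}}\le C\sum_n\jn^{2s+1/2}\|u_n\|_4^2\le C+C\sum_n\jn^{2s}\|f_n\|^2_{4/3}\le C+C\|f\|^2_{L^{4/3}_xH^s_\theta}.
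\]
Induction from $s=0$ gives the bounds in (a), and shows that $u_n$ is rapid in $L^4$.

\smallskip
{\it Step 3. Boundedness.}
Since $u_n$ is bounded in $H^1$, it is rapid in $L^p$ for $2<p<6$, by interpolation. Hence $f_n$ is rapid in $L^{5/3}$, and
\[
u_n=(1-\Delta)^{-1}\big((1+\tau_n)u_n-f_n\big)
\]
is rapid in $L^\infty$. Thus $M\in L^\infty$. Elliptic regularity now shows that $u$ is smooth.

\smallskip
{\it Step 4. Decay like $\jx^{-1}$.}
Fix $j$ and let $\Phi=\sum_n\jn^j|u_n|$, which lies in $L^p$ for $2<p\le\infty$. By Lemma \ref{lem:helm}(a),
\[
\Phi\le|x|^{-1}*(A\Phi),\qquad A:=C(|V|+\Phi^2)\in L^{5/4}\cap L^\infty .
\]
We have $\jx/(|x-y|\langle y\rangle)\le|x-y|^{-1}+\langle y\rangle^{-1}$. So for large $r$ the positive operator $Gh:=|x|^{-1}*(1_{|x|>r}Ah)$ has norm at most $1/2$, both on $L^\infty$ and on $\jx^{-1}L^\infty$. Iterating the inequality $\Phi\le C\jx^{-1}+G\Phi$ gives $\Phi\le C\jx^{-1}$.

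\smallskip
{\it Step 5. Proof of (b).}
By Step 4, $\jx^3f_n$ is rapid in $L^\infty$, so $\jx f_n$ is rapid in $L^2$. Lemma \ref{lem:helm}(b) shows that $u_n$ is rapid in $L^2$. Estimate one factor of each cubic term in $L^2$, and the other two by $C\jx^{-1}$. It follows that $\jx^2f_n$ is rapid in $L^2$. Hence $\jx u_n$, for $\tau_n\ne0$, is rapid in $L^2$.

If $\lambda\in\Lambda_0$, then $\int f_0=0$ by Lemma \ref{lem:helm}(c), and therefore
\[
|u_0(x)|\le\frac1{4\pi}\int\Big|\frac1{|x-y|}-\frac1{|x|}\Big|\,|f_0(y)|\,dy\le C|x|^{-3/2}\qquad(|x|\ge1).
\]
The last inequality follows from $\jx^2f_0\in L^2$ and the Cauchy-Schwarz inequality. Apply it separately to the regions $|y|\le|x|/2$, $|x-y|\le|x|/2$, and the rest.

Every cubic term in $f_n$ either contains a factor with non-zero $\tau$, or equals $|u_0|^2u_0$ with $\lambda\in\Lambda_0$. In both cases its product with $\jx^3$ lies in $L^2$, and $\jx^3f_n$ is rapid in $L^2$. By Lemma \ref{lem:helm}(b), $\jx^2u_n$, for $\tau_n\ne0$, is rapid in $H^2\subset L^\infty$. This proves (b).

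\smallskip
{\it Step 6. Proof of (c).}
If $|u|$ is independent of $\theta$, each non-zero $u_n$ is an eigenfunction of $-\Delta+V+g|u|^2$, with eigenvalue $\tau_n$. The potential here is smooth and $O(\jx^{-3})$. So the operator is bounded below and, by Kato's theorem \cite{Ka}, has no positive eigenvalues. Hence only finitely many $u_n$ are non-zero.

Suppose the largest and smallest such indices $n_+$ and $n_-$ are different. The extreme Fourier coefficient of $|u|^2$ is $u_{n_+}\overline{u_{n_-}}$, and it must vanish identically. Then $u_{n_-}$ vanishes on a non-empty open set, which contradicts unique continuation. So $u$ has at most one harmonic, and $\psi$ is a standing wave. \hfill$\square$

\end{document}
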